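\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[left=2.2cm,right=2.2cm,top=3cm,bottom=3.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\ov}[1]{\overline{#1}}
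\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\name}[1]{\textsc{#1}}
\allowdisplaybreaks

\begin{document}

\title{Anomalous Dissipation for the Unforced Primitive Equations with Generic Smooth Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper establishes anomalous dissipation of energy for the three-dimensional viscous primitive equations, with no external force and with a smooth initial datum that does not depend on the viscosity. For a dense set of $C^\infty$ data, the unique global smooth solution dissipates an amount of energy which is bounded below uniformly for all small horizontal viscosities. This happens on every time interval $(0,T)$, and uniformly in the vertical viscosity. For a Baire generic $C^\infty$ datum the same is true along a sequence of viscosities.

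As a consequence, the corresponding vanishing viscosity limits do not solve the Cauchy problem for the hydrostatic Euler equations, although convex integration provides infinitely many weak solutions of this problem. The proof shows that a generic three-dimensional flow is hydrostatically unstable. It then places in a single smooth datum infinitely many waves, tuned so that for each small viscosity the instability reaches order one at the dissipative scale on a region of fixed volume.
\end{abstract}

\tableofcontents

\section{Introduction} \label{sec:intro}

\subsection{Anomalous dissipation}

Turbulent flows are observed to dissipate energy at a rate which stays positive as the viscosity tends to zero. This is called \emph{anomalous dissipation}, or the \emph{zeroth law of turbulence}; see \cite{Drivas} for a survey. It is the main physical reason for studying weak solutions of inviscid equations which satisfy an energy inequality.

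On the inviscid side, convex integration produces such solutions in abundance. For the incompressible Euler equations we mention \name{De~Lellis}-\name{Sz\'ekelyhidi}~\cite{DS}, \name{Isett}~\cite{Isett}, and the recent existence theorem of \name{Demmel}-\name{Wiedemann}~\cite{DW} for all $L^2$ data. \name{Boutros}-\name{Markfelder}-\name{Titi}~\cite{BMT26} developed a framework which covers several geophysical models. For the hydrostatic Euler equations, improving on \cite{CM}, they obtained infinitely many weak solutions for all bounded data, and, for some data, admissible solutions whose natural energy strictly decreases.

These results lead to two questions which convex integration does not answer.
\begin{itemize}
\item Do solutions of the viscous equations really lose energy in the vanishing viscosity limit, when nothing singular is put into the data or into a force?
\item Does the vanishing viscosity limit select one of the inviscid weak solutions, as it does for shear flows \cite{BTW}?
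\end{itemize}

For the Navier-Stokes equations, \name{Bru\`e}-\name{De~Lellis}~\cite{BD} obtained anomalous dissipation from a fixed smooth datum by means of a force which depends on the viscosity and becomes singular in the limit; see also \cite{BCCDS,CP}. For passive scalars in a prescribed rough velocity field we refer to \cite{DEIJ,CCS,AV}. In this paper we address both questions for the primitive equations. For generic smooth data, and along suitable sequences of viscosities, the answer to the first is yes and the answer to the second is no. For a dense set of smooth data this is true along every sequence.

\subsection{The primitive equations}

Let $\Omega=\T^2\times(0,1)$, where $\T=\R/\Z$. We write $x\in\T^2$ for the horizontal and $z$ for the vertical variable. Throughout, $\nabla$, $\Div$ and $\Delta$ act on $x$ only. The viscous primitive equations read
\begin{align}
\partial_tu+u\cdot\nabla u+w\,\partial_zu+f_0u^\perp+\nabla p&=\nu\Delta u+\mu\,\partial_z^2u, \label{eq:pe1}\\
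\Div u+\partial_zw=0,\qquad \partial_zp&=0. \label{eq:pe2}
\end{align}
The unknowns are the horizontal velocity $u\in\R^2$, the vertical velocity $w$ and the pressure $p$. The numbers $\nu,\mu>0$ are the horizontal and vertical viscosities. The Coriolis parameter $f_0\in\R$ is fixed throughout, and may be zero. We impose the stress-free conditions
\begin{equation}\label{eq:bc}
w=0,\qquad \partial_zu=0\qquad\text{ at }z=0,1 .
\end{equation}

As usual, we encode \eqref{eq:bc} by regarding $u$ as an even, and $w$ as an odd, $2$-periodic function of $z$. We denote vertical averages by $\ov f:=\int_0^1f\dd z$. The space of smooth initial data is the Fr\'echet space
$$
\sD:=\big\{u_0\in C^\infty(\T^2\times(\R/2\Z);\R^2)\ \big|\ u_0\text{ is even in }z,\ \Div\ov{u_0}=0\big\},
$$
and $\sD^m$ denotes its closure in $H^m$.

We use the global regularity theorem of \name{Cao}-\name{Titi}~\cite{CT}; see \name{Petcu}~\cite{Petcu} for the periodic setting and for higher regularity. It states that for $\nu,\mu>0$, $m\in\N$ and $u_0\in\sD^m$, the problem \eqref{eq:pe1}-\eqref{eq:bc} has a unique global strong solution $u^{\nu,\mu}$, which belongs to $L^\infty(0,T;H^m)\cap L^2(0,T;H^{m+1})$ for every $T$. In particular, $u^{\nu,\mu}$ is smooth if $u_0\in\sD$. It satisfies
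\begin{equation}\label{eq:energy}
\tfrac12\|u^{\nu,\mu}(T)\|_{L^2}^2+\int_0^T\Big(\nu\|\nabla u^{\nu,\mu}\|_{L^2}^2+\mu\|\partial_zu^{\nu,\mu}\|_{L^2}^2\Big)\dd t=\tfrac12\|u_0\|_{L^2}^2 .
\end{equation}

Setting $\nu=\mu=0$, and keeping only the condition on $w$ in \eqref{eq:bc}, one obtains the \emph{hydrostatic Euler equations}. The following notion includes the bounded weak solutions of \cite[Sect.~1.2.5]{BMT26}.

\begin{defn}\label{defn:weak}
Let $u\in L^\infty(0,T;L^2(\Omega))$, $w\in L^2((0,T)\times\Omega)$ and $p\in L^1((0,T)\times\T^2)$. We call $(u,w,p)$ a \emph{weak solution} of the hydrostatic Euler equations with initial datum $u_0$ if $(u,w)$ is weakly divergence free and tangent to $\partial\Omega$, and
$$
\int_0^T\!\!\int_\Omega\Big[u\cdot\partial_t\phi+u\otimes u:\nabla\phi+wu\cdot\partial_z\phi-f_0u^\perp\cdot\phi+p\Div\phi\Big]+\int_\Omega u_0\cdot\phi(0)=0
$$
for all $\phi\in C_c^\infty([0,T)\times\T^2\times[0,1];\R^2)$.
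\end{defn}

\name{Renardy}~\cite{Renardy} showed that the hydrostatic Euler equations are linearly ill-posed near certain shear flows. Nonlinear ill-posedness near such flows is due to \name{Han-Kwan}-\name{Nguyen}~\cite{HN}; see \cite{ILT,BCE} for rotating and stratified fluids. These are the results closest to ours in their mechanism. They concern sequences of data which converge to a special steady state. Regarding the inviscid limit, \name{Kukavica}-\name{Lombardo}-\name{Sammartino}~\cite{KLS} proved convergence for a short time for analytic data. Onsager-type conditions for energy conservation were found in \cite{BMT23}, and \name{Ne\v{c}asov\'a~et~al.}~\cite{NTWZ} gave a condition which excludes anomalous dissipation. To our knowledge, no smooth datum was known for which the unforced system \eqref{eq:pe1}-\eqref{eq:bc} dissipates anomalously.

\subsection{Main results}

We are interested in the inequality
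\begin{equation}\label{eq:anomaly}
\nu\int_0^{\nu|\log\nu|^2}\|\nabla u^{\nu,\mu}(t)\|_{L^2(\Omega)}^2\dd t\ \geq\ \sE_*\qquad\text{ for all }\mu\in(0,1],
\end{equation}
with a constant $\sE_*>0$ that does not depend on $\nu$.

\begin{thm}\label{thm:dense}
There is a dense set of data $u_0\in\sD$ for each of which there exist $\sE_*>0$ and $\nu_*>0$ such that \eqref{eq:anomaly} holds for every $\nu\in(0,\nu_*)$. In particular, for these data
$$
\liminf_{\nu\to0}\ \nu\int_0^T\|\nabla u^{\nu,\nu}(t)\|_{L^2(\Omega)}^2\dd t\geq\sE_*\qquad\text{ for every }T>0 .
$$
\end{thm}

\begin{thm}\label{thm:generic}
Let $\sX=\sD$, or $\sX=\sD^m$ with $m\geq5$. There is a residual set of data $u_0\in\sX$ for each of which there exist $\sE_*>0$ and a sequence $\nu_k\to0$ such that \eqref{eq:anomaly} holds for every $\nu=\nu_k$.
\end{thm}

\begin{cor}\label{cor:selection}
Let $u_0$ be as in Thm.~\ref{thm:dense} and $\nu_k\to0$ be arbitrary, or let $u_0$ and $\nu_k$ be as in Thm.~\ref{thm:generic}. Let $\mu_k\in(0,1]$ and $T>0$. Then every weak-$\ast$ limit point $u$ of $u^{\nu_k,\mu_k}$ in $L^\infty(0,T;L^2(\Omega))$ satisfies
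\begin{equation}\label{eq:drop}
\tfrac12\|u(t)\|_{L^2}^2\leq\tfrac12\|u_0\|_{L^2}^2-\sE_*\qquad\text{ for a.e. }t\in(0,T).
\end{equation}
Moreover, $u$ is not the horizontal velocity of any weak solution of the hydrostatic Euler equations with initial datum $u_0$.
\end{cor}

For $f_0=0$, the data of Thm.~\ref{thm:dense} thus have infinitely many weak solutions by \cite{BMT26}, and none of them is a vanishing viscosity limit from the same datum.

\begin{rem}
Some data have to be excluded. For example, if $u_0\in\sD$ does not depend on $z$, the system reduces to the two-dimensional Navier-Stokes equations and there is no anomaly.
\end{rem}

\begin{rem}
Let us also say what is not proved. The constant $\sE_*$ is small and is not computed. For generic data we obtain only a sequence of viscosities. The dissipation which we detect occurs in an initial layer, and we do not describe the flow after it. Finally, the mechanism relies on the hydrostatic approximation and does not apply to the Navier-Stokes equations.
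\end{rem}

\subsection{Idea of the proof and organization of this paper}

On an unstable hydrostatic shear flow, a wave of horizontal frequency $\Lambda$ grows at the rate $\gamma\Lambda-\nu\Lambda^2$, where $\gamma>0$ depends on the vertical profile and on the direction of the wave. The fastest wave has $\Lambda=\gamma/(2\nu)$. If it keeps an amplitude $\delta$ on a region of fixed volume for a time $\nu$, it dissipates an energy of order $\delta^2$. Three difficulties separate this observation from Thm.~\ref{thm:dense}.

First, the instability has to be generic. After the preliminaries of Sect.~\ref{sec:prelim}, we prove this in Sect.~\ref{sec:instability}. We use directions almost orthogonal to the difference between the velocities at the top and at the bottom. (The freedom to choose the direction in a turning shear flow is a classical idea, see, e.g., \cite{Blumen}.)

Second, the wave has to be followed from a superpolynomially small amplitude up to order one, on a background which is not a steady state. This is the purpose of the stability estimate in Sect.~\ref{sec:stability}. We borrow the hyperbolic rescaling from \name{M\'etivier}~\cite{Metivier} and \cite{HN}, the use of an almost maximal growth rate from \name{Guo}-\name{Strauss}~\cite{GS}, and the use of high order approximate solutions from \name{Grenier}~\cite{Grenier}.

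Third, one datum has to serve all viscosities, while $\gamma$ depends on $x$. An arbitrary perturbation would become large first on a vanishingly small set. We give the frequency $\Lambda$ the amplitude
$$
\Big(\frac{\gamma(x)}{2\Lambda}\Big)^{n\gamma(x)^2/4},
$$
where $n$ tends to infinity slowly with $\Lambda$. Then for every $\nu$, and at every $x$ in a fixed region, the locally fastest waves reach order one at the same time $t=n\nu|\log\nu|$. This construction is carried out in Sect.~\ref{sec:construction}.

The main results are proved in Sect.~\ref{sec:proofs}. Appendix~\ref{app} contains two standard facts on Fourier multipliers.

\section{Preliminaries and reformulation of the problem} \label{sec:prelim}

From now on all horizontal vector fields and all profiles are even and $2$-periodic in $z$.

\subsection{The equation in the fast time}

We first remove the rotation of the mean flow. Let $m_0$ be the mean of $u_0$, and let $y''=-f_0(m_0+y')^\perp$ with $y(0)=y'(0)=0$. We replace $u$ by $u(t,x+y(t),z)-y'(t)$. This changes neither the datum nor the norms of the spatial derivatives of $u$. The new field has mean $m_0$ at all times, and the Coriolis term becomes $f_0(u-m_0)^\perp$. As $(\ov u-m_0)^\perp$ is a periodic gradient, we may replace this term by
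$$
\sC u:=f_0(u-\ov u)^\perp .
$$

Next we set $If(z):=\int_0^z(f-\ov f)\dd z'$ and $Q:=-\nabla\Delta^{-1}\Div\Div$. Thus $Q=\ii q(D)$, where $D=-\ii\nabla$ and
$$
q(k)G:=-\frac{k\cdot Gk}{|k|^2}\,k\quad\text{ for matrices }G,\qquad q(0):=0 .
$$
Then $w=-I\Div u$, and averaging \eqref{eq:pe1} in $z$ gives $\nabla p=Q(\ov{u\otimes u})$. For arbitrary fields $a,b$, with no constraint on their divergence, we define
$$
B(a,b):=a\cdot\nabla b-(I\Div a)\,\partial_zb+Q(\ov{a\otimes b}).
$$
In the fast time $s=t/\nu$, the solution satisfies $\sN(u)=0$, where
\begin{equation}\label{eq:N}
\sN(u):=\partial_su+\nu B(u,u)+\nu\sC u-\nu^2\Delta u-\nu\mu\,\partial_z^2u .
\end{equation}

We use the norms
$$
\|f\|_{m,\nu}:=\max_{|\alpha|+l\leq m}\nu^{|\alpha|}\|\partial_x^\alpha\partial_z^lf\|_{L^\infty},\qquad \|f\|_\sharp:=\|f\|_{L^\infty}+\|\partial_zf\|_{L^\infty}.
$$
Lemma~\ref{lemma:app}~(b), applied in the variable $x/\nu$, shows that
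\begin{equation}\label{eq:bilinear}
\|\nu B(a,b)\|_\sharp\leq C\|a\|_{2,\nu}\|b\|_{2,\nu}
\end{equation}
with an absolute constant $C$.

\subsection{Linearization at a shear flow}

Let $\sZ$ be the space of continuous $\C^2$-valued profiles, with the supremum norm. If $U=U(z)$ is an $\R^2$-valued $C^1$ profile and $f=e^{\ii k\cdot x}g(z)$, then $B(U,f)+B(f,U)=\ii e^{\ii k\cdot x}A_U(k)g$, where
\begin{equation}\label{eq:A}
A_U(k)g:=(k\cdot U)g-U'\,I(k\cdot g)+2q(k)\,\ov{U\otimes g}.
\end{equation}
The operator $A_U(k)$ is bounded on $\sZ$. It is linear in $U$, homogeneous of degree one in $k$, and smooth in $k\neq0$.

For a continuous real profile $W$ and $c\in\C\setminus\R$, let
$$
F_W(c):=\int_0^1\frac{\dd z}{(W(z)-c)^2},\qquad \gamma(W):=\max\big(\{0\}\cup\{\Im c\,|\,F_W(c)=0\}\big).
$$
The zeros of $F_W$ satisfy $|c|\leq C\|W\|_{L^\infty}$. By Rouch\'e's theorem, $\gamma$ is therefore continuous in the supremum norm. Note that $W$ is not constant if $\gamma(W)>0$. The equation $F_W(c)=0$ is the classical long wave dispersion relation, cf.~\cite{Renardy}.

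\begin{lemma}\label{lemma:resolvent}
Let $|\omega|=1$, $W=\omega\cdot U$ and $A=A_U(\omega)$. If $c\notin\R$ and $F_W(c)\neq0$, then $A-c$ is invertible on $\sZ$. The function $F_W(c)(A-c)^{-1}$ extends holomorphically to $\C\setminus\R$, and is jointly continuous in $c$, $\omega$ and $U\in C^1$. If $c$ is a simple zero of $F_W$, with spectral projection $\Pi$, and $\varphi$ is a scalar profile with $\ov\varphi=0$, then
\begin{equation}\label{eq:projection}
\omega\cdot\Pi(\varphi\omega)=\frac{\psi_c'}{F_W'(c)}\int_0^1\frac{\varphi\dd z}{(W-c)^2},\qquad\text{ where }\quad\psi_c:=(W-c)\int_0^z\frac{\dd z'}{(W-c)^2}.
\end{equation}
\end{lemma}

\begin{proof}
We solve $(A-c)g=h$. Let the indices $1$ and $2$ denote the components along $\omega$ and $\omega^\perp$. The second equation is $(W-c)g_2=h_2+U_2'\,Ig_1$, and it determines $g_2$ from $g_1$. The first one is
$$
(W-c)g_1-W'Ig_1-2\,\ov{Wg_1}=h_1 .
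$$
Averaging and integrating by parts, we find $\ov{g_1}=-\ov{h_1}/(c+\ov W)$. The function $\psi=Ig_1$ then satisfies
\begin{equation}\label{eq:psi}
(W-c)^2\Big(\frac{\psi}{W-c}\Big)'=h_1-(W-c)\ov{g_1}+p_0,\qquad\psi(0)=\psi(1)=0,
\end{equation}
with $p_0=2\,\ov{Wg_1}$. Conversely, suppose that \eqref{eq:psi} holds with the above value of $\ov{g_1}$ and some constant $p_0$, and put $g_1=\ov{g_1}+\psi'$. Then averaging shows that $p_0=2\,\ov{Wg_1}$.

Problem \eqref{eq:psi} is solvable, by one integration, exactly if
$$
p_0F_W(c)=-\int_0^1\frac{h_1-(W-c)\ov{g_1}}{(W-c)^2}\dd z .
$$
This gives an explicit formula for the resolvent, from which all claims follow.
\end{proof}

\section{Generic instability} \label{sec:instability}

For $V\in\sD$ we set
$$
\Gamma(V):=\max_{x\in\T^2,\ |\omega|=1}\gamma\big(\omega\cdot V(x,\cdot)\big).
$$
This is a continuous function of $V$ in the supremum norm.

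\begin{defn}\label{defn:base}
\begin{enumerate}
\item A real profile $W$ is \emph{simply unstable} if $\gamma(W)>0$, there is only one zero $c$ of $F_W$ with $\Im c=\gamma(W)$, and this zero is simple.
\item We call $V_*\in\sD$ a \emph{base flow} if there are $x_*\in\T^2$ and $\omega=\xi/|\xi|$, with $\xi\in\Z^2\setminus\{0\}$, such that $W_*:=\omega\cdot V_*(x_*,\cdot)$ is simply unstable and $\gamma(W_*)^2>0.99\,\Gamma(V_*)^2$.
\end{enumerate}
\end{defn}

\subsection{Density of base flows}

\begin{prop}\label{prop:base}
Base flows are dense in $\sD$.
\end{prop}

\begin{proof}
We only use perturbations of the form $\zeta(z)\omega$, and these lie in $\sD$.

\emph{Step 1: the set $\{\Gamma>0\}$ is dense.} Let $V\in\sD$ and fix any $x$. Choose a unit vector $\omega$ orthogonal to $V(x,1)-V(x,0)$, and let $W=\omega\cdot V(x,\cdot)$. Adding a constant to $W$ does not change $\gamma(W)$, so we may assume that $W(0)=W(1)=0$.

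The function $W/\sin^2(\pi z)$ is smooth. By Sard's theorem, its restriction to $(0,1)$ has arbitrarily small regular values $\vartheta$ which differ from its values at $z=0,1$. After replacing $W$ by $W-\vartheta\sin^2(\pi z)$, the numbers $\alpha_0:=W''(0)/2$ and $\alpha_1:=W''(1)/2$ are non-zero, and all zeros of $W$ in $(0,1)$ are simple.

Let $\zeta$ be a smooth profile which equals $0$ near $z=0$ and $1$ near $z=1$. As $\eta\searrow0$,
$$
\eta^{3/2}F_{W\pm\eta\zeta}(\eta c)\ \to\ G_\pm(c):=\int_0^\infty\frac{\dd t}{(\alpha_0t^2-c)^2}+\int_0^\infty\frac{\dd t}{(\alpha_1t^2\pm1-c)^2},
$$
locally uniformly in $\Im c>0$. Indeed, near the end points we substitute $z=\sqrt\eta\,t$ or $1-z=\sqrt\eta\,t$ and use dominated convergence. On the rest of the interval $W$ has only simple zeros, so this part contributes at most $C\eta^{3/2}\int(W^2+\eta^2)^{-1}=O(\eta^{1/2})$.

With principal branches we have $G_\pm(c)=\beta_0c^{-3/2}+\beta_1(c\mp1)^{-3/2}$. Here $\beta_j=\frac\pi4|\alpha_j|^{-1/2}$ if $\alpha_j<0$, and $\beta_j=-\ii\frac\pi4\alpha_j^{-1/2}$ if $\alpha_j>0$. Hence $G_\pm(c)=0$ means
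$$
(1\mp1/c)^{3/2}=-\beta_1/\beta_0 .
$$
As $c$ runs through the upper half plane, $1-1/c$ covers the upper and $1+1/c$ the lower half plane. The two left-hand sides therefore take all non-zero values with argument in $(0,\frac{3\pi}2)$ and in $(-\frac{3\pi}2,0)$, respectively. The right-hand side has argument $\pi$ or $\pm\frac\pi2$. So $G_+$ or $G_-$ has a zero. By Hurwitz's theorem, $\gamma(W\pm\eta\zeta)>0$ for the corresponding sign and all small $\eta$.

\emph{Step 2: a smooth profile $W$ with $\gamma(W)>0$ is a $C^\infty$ limit of simply unstable profiles.} Choose $\gamma_0\in(0,\gamma(W))$ such that $F_W$ has no zero with $\Im c=\gamma_0$. In any sufficiently small open $C^\infty$ neighbourhood of $W$, the total multiplicity of the zeros with $\Im c>\gamma_0$ is constant. Pick $W_1$ in this neighbourhood for which the number of distinct such zeros $c_1,\dots,c_p$ is maximal.

Near $W_1$ the zeros cannot split. So each $c_i$ is a simple zero of a fixed $c$-derivative of $F$, and depends smoothly on the profile. Differentiating $F_{W_1+\eta\zeta}(c_i)=0$ at $\eta=0$ gives
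$$
F_{W_1}'(c_i)\,\dot c_i=2\int_0^1\frac{\zeta\dd z}{(W_1-c_i)^3}.
$$
The right-hand side is non-zero for some $\zeta$, so $c_i$ is simple.

For $i\neq j$ it follows that $\Im(\dot c_i-\dot c_j)=\int_0^1\zeta\,R_{ij}(W_1)\dd z$, where $R_{ij}$ is a real rational function with a pole at $c_i$. As $W_1$ is not constant, $R_{ij}(W_1)\not\equiv0$. We choose $\zeta$ so that none of these finitely many integrals vanishes. For small $\eta\neq0$ the zeros $c_i$ then have distinct imaginary parts, and $W_1+\eta\zeta$ is simply unstable.

\emph{Step 3: conclusion.} If $\Gamma(V)>0$, then by continuity there are $x_*$ and a rational direction $\omega$ with $\gamma(\omega\cdot V(x_*,\cdot))^2>0.99\,\Gamma(V)^2$. This inequality survives the small perturbation given by Step~2.
\end{proof}

\subsection{Growth near a base flow}

Given a base flow, we write $U_*:=V_*(x_*,\cdot)$ and denote by $c_*$ the zero of $F_{W_*}$ with the largest imaginary part. We set
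\begin{equation}\label{eq:sigma}
\sigma:=\tfrac14\Gamma(V_*)^2,\qquad\varphi:=\Re\,(W_*-c_*)^{-2}.
\end{equation}
Then $\ov\varphi=\Re F_{W_*}(c_*)=0$. Also $\varphi\not\equiv0$, because $W_*$ is not constant.

\begin{lemma}\label{lemma:growth}
There are $\delta_1,C>0$ such that the following holds for smooth profiles $U$ with $\|U-U_*\|_{C^1}\leq\delta_1$.
\begin{enumerate}
\item The number $\gamma=\gamma(\omega\cdot U)$ is a smooth function of $U$ with respect to the supremum norm, with bounded derivatives of every order. It satisfies $0.99\sigma\leq\gamma^2/4\leq1.01\sigma$.
\item For $l\geq0$ and $\tau\geq0$ we have $\|e^{-\ii\tau A_U(\omega)}\|_{C^l\to C^l}\leq C_le^{\gamma\tau}$. The constant $C_l$ depends only on the base flow, on $l$ and on a bound for $\|U\|_{C^{l+1}}$.
\item For $\tau\geq C$ we have $\|e^{-\ii\tau A_U(\omega)}(\varphi\omega)\|_{L^2(0,1)}\geq C^{-1}e^{\gamma\tau}$.
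\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\gamma_1\in(0,\Im c_*)$ larger than the imaginary parts of all other zeros of $F_{W_*}$. For $U$ near $U_*$, the function $F_{\omega\cdot U}$ has exactly one zero $c$ with $\Im c\geq\gamma_1$. It is simple and close to $c_*$. The implicit function theorem gives (a).

We integrate the resolvent over the boundary of $\{|c'|<R,\ \Im c'<\gamma_1\}$ with $R$ large, and add the residue at $c$. By Lemma~\ref{lemma:resolvent},
$$
e^{-\ii\tau A_U(\omega)}=e^{-\ii\tau c}\,\Pi+O(e^{\gamma_1\tau})\qquad\text{ on }\sZ,
$$
uniformly in $U$. This proves (b) for $l=0$. It also proves (c), because \eqref{eq:projection} is continuous in $U$ and does not vanish at $U_*$. Indeed $\psi_{c_*}'(0)\neq0$, and the real part of the integral in \eqref{eq:projection} is $\int\varphi^2>0$.

For $l\geq1$, the function $g(\tau)=e^{-\ii\tau A_U(\omega)}g(0)$ satisfies
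$$
\big|(\partial_\tau+\ii\,\omega\cdot U)\partial_z^lg\big|\leq C(l)\|U\|_{C^{l+1}}\|g\|_{C^{l-1}} .
$$
Since $\omega\cdot U$ is real and $\gamma$ is bounded away from zero, (b) follows by induction.
\end{proof}

\section{Stability of approximate solutions} \label{sec:stability}

In this section $V_*$ is a base flow, $\sigma$ is given by \eqref{eq:sigma}, and
$$
\beta:=1.05\,\sigma .
$$
All constants depend only on $V_*$ and $f_0$. The next statement says that, near $V_*$, errors grow at a rate of at most $\beta$ in the fast time. It is essential that the constants do not depend on the length $S$ of the time interval.

\begin{prop}\label{prop:stability}
There are $\delta_0,\nu_0,C_0>0$ with the following property. Let $\nu\leq\nu_0$, $\mu\in(0,1]$, $S>0$ and $0<\epsilon\leq\delta_0$. Let $u$ and $a$ be smooth real fields, defined for $0\leq s\leq S$, such that $\sN(u)=0$ and
$$
\|a(s)-V_*\|_{2,\nu}\leq\delta_0,\qquad\|\sN(a)(s)\|_\sharp\leq\epsilon e^{-\beta(S-s)},\qquad\|u(0)-a(0)\|_{1,\nu}\leq\epsilon e^{-\beta S}.
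$$
Then $\|u(s)-a(s)\|_{1,\nu}\leq C_0\,\epsilon\,e^{-\beta(S-s)}$ for $0\leq s\leq S$.
\end{prop}

In the proof we use the variable $X=x/\nu\in\R^2$, and $\nabla,\Delta,D,Q,B$ refer to $X$. With $\lambda:=\nu\mu$ we then have
$$
\sN(u)=\partial_su+B(u,u)+\nu\sC u-\Delta u-\lambda\partial_z^2u .
$$

\subsection{The problem with frozen coefficients}

For $U=V_*(x,\cdot)$ with $x$ fixed, consider the semigroup on $\sZ$ given by
$$
\sM(s,k):=\exp\big(s(\lambda\partial_z^2-|k|^2-\ii A_U(k))\big),\qquad k\in\R^2 .
$$

\begin{lemma}\label{lemma:kernel}
For all sufficiently small $\lambda$, the operators $\sM(s,D)$, $\sM(s,D)\partial_{X_i}$ and $\sM(s,D)Q$ are convolutions in $X$ with operator-valued kernels $\sK$ which satisfy
$$
\int_{\R^2}\|\sK(s,X)\|\,(1+|X|^{1/2})\dd X\leq Cs^{-d/2}e^{1.03\sigma s}.
$$
Here $d=0$ for the first operator and $d=1$ for the others. The bound is uniform in $x$, $\lambda$ and $s>0$.
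\end{lemma}

\begin{proof}
\emph{Step 1: growth of the symbol.} Write $A=A_U(k)$. By Lemma~\ref{lemma:resolvent}, a contour integral and compactness in $(x,k/|k|)$, we have $\|e^{-\ii sA}\|\leq Ce^{1.001\,\Gamma(V_*)|k|s}$. Hence $e^{-s|k|^2}\|e^{-\ii sA}\|\leq Ce^{1.003\sigma s}$. Fix $s_0>0$ such that $Ce^{1.003\sigma s_0}\leq\frac12e^{1.01\sigma s_0}$, and fix $k_0$ such that $\|A\|\leq\frac12k_0|k|$.

The heat semigroup $H(s):=e^{s\lambda\partial_z^2}$ is a contraction on $\sZ$, and
$$
\|[H(s),A]\|\leq C|k|\sqrt{\lambda s}.
$$
For the first term in \eqref{eq:A} this holds because $U$ is Lipschitz. Let $A'$ be the sum of the other two terms. Then $(H-1)A'$ obeys the bound because $A'$ maps $\sZ$ into Lipschitz functions. So does $A'(H-1)$, because $H$ commutes with $I$ and is symmetric.

By Duhamel's formula, $G(s):=e^{s(\lambda\partial_z^2-\ii A)}-H(s)e^{-\ii sA}$ satisfies
$$
G(s)=-\ii\int_0^sH(s-s')\Big(AG(s')-[H(s'),A]e^{-\ii s'A}\Big)\dd s' .
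$$
By Gr\"onwall's inequality, $\|G(s_0)\|\leq C\sqrt\lambda$ for $|k|\leq k_0$. For such $k$ and small $\lambda$ we obtain $\|\sM(s_0,k)\|\leq e^{1.01\sigma s_0}$, and by iteration $\|\sM(s,k)\|\leq Ce^{1.01\sigma s}$. For $|k|\geq k_0$ we have $\|\sM(s,k)\|\leq e^{s\|A\|-s|k|^2}\leq e^{-s|k|^2/2}$. Together, for some $\vartheta\in(0,\frac14]$,
\begin{equation}\label{eq:symbol}
\|\sM(s,k)\|\leq Ce^{1.02\sigma s-2\vartheta s|k|^2}\qquad\text{ for all }s\geq0,\ k\in\R^2 .
\end{equation}

\emph{Step 2: the kernels.} We differentiate in $k$ by Duhamel's formula and use \eqref{eq:symbol} for each factor. For $1\leq|\alpha|\leq4$ this gives
$$
\|\partial_k^\alpha\sM(s,k)\|\leq C|k|^{-|\alpha|}\sum_{p=1}^4\big(s|k|+s|k|^2\big)^pe^{1.02\sigma s-2\vartheta s|k|^2}.
$$
The same bound with $\alpha=0$ holds for $\sM(s,k)-e^{-s|k|^2}H(s)$. Let $P(k)$ be one of
$$
\sM(s,k/\sqrt s)-e^{-|k|^2}H(s),\qquad\sM(s,k/\sqrt s)\,k_i,\qquad\sM(s,k/\sqrt s)\,q(k).
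$$
Then $\|\partial^\alpha P(k)\|\leq C(1+s)^2e^{1.02\sigma s}|k|^{1-|\alpha|}e^{-\vartheta|k|^2}$ for $|\alpha|\leq4$. We apply Lemma~\ref{lemma:app}~(a), undo the scaling, and in the first case add the Gaussian kernel. The result is
$$
\|\sK(s,X)\|\leq C(1+s)^2e^{1.02\sigma s}s^{-1-d/2}\big(1+|X|/\sqrt s\big)^{-3},
$$
which implies the claim.
\end{proof}

\subsection{Proof of Prop.~\ref{prop:stability}}

The difference $f=u-a$ solves
\begin{equation}\label{eq:difference}
\partial_sf-\Delta f-\lambda\partial_z^2f+B(u,f)+B(f,a)+\nu\sC f=-\sN(a).
\end{equation}
Let $[0,s_1]\subseteq[0,S]$ be the maximal interval on which $\|f\|_{1,\nu}\leq\delta_0^{1/2}$. We set $\eta:=\delta_0^{1/2}+\nu^{1/2}$ and
$$
Y:=\sup_{s\leq s_1}e^{\beta(S-s)}\big(\|f\|_{L^\infty}+\|\nabla f\|_{L^\infty}\big),\qquad Z:=\sup_{s\leq s_1}e^{\beta(S-s)}\|\partial_zf\|_{L^\infty}.
$$

To estimate $Y$, fix $X_0\in\R^2$ and let $U=V_*(\nu X_0,\cdot)$. We write \eqref{eq:difference} as
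$$
\partial_sf-\Delta f-\lambda\partial_z^2f+B(U,f)+B(f,U)=g+QG,
$$
where
\begin{align*}
g&:=-\sN(a)-\nu\sC f-(u-U)\cdot\nabla f+(I\Div u)\partial_zf-f\cdot\nabla a+(I\Div f)\partial_z(a-U),\\
G&:=-\ov{(u-U)\otimes f}-\ov{f\otimes(a-U)}.
\end{align*}
Since $\min\{1,\nu|X-X_0|\}\leq\nu^{1/2}|X-X_0|^{1/2}$, each of $u-U$, $a-U$, $\partial_z(a-U)$, $\nabla u$ and $\nabla a$ is bounded by $C\eta(1+|X-X_0|^{1/2})$. Therefore
$$
|g|+|G|+|\nabla G|\leq C\big(\epsilon+\eta(Y+Z)\big)\big(1+|X-X_0|^{1/2}\big)e^{-\beta(S-s)}.
$$
Now we evaluate Duhamel's formula
$$
f(s)=\sM(s,D)f(0)+\int_0^s\sM(s-s',D)\big(g+QG\big)(s')\dd s'
$$
and its gradient at $X_0$. In the gradient, the derivative is put on $f(0)$, on the kernel acting on $g$, and on $G$, respectively. Lemma~\ref{lemma:kernel} applies to all terms. As $\beta>1.03\sigma$ and $X_0$ is arbitrary, we obtain
\begin{equation}\label{eq:Y}
Y\leq C\epsilon+C\eta(Y+Z).
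\end{equation}

To estimate $Z$, we differentiate \eqref{eq:difference} in $z$, which removes the pressure. For $h=\partial_zf$ we find
\begin{align*}
\big(\partial_s+u\cdot\nabla-(I\Div u)\partial_z-\Delta-\lambda\partial_z^2\big)h
={}&-\partial_z\sN(a)+\Big[(\partial_zI\Div u)h-h\cdot\nabla a-\nu f_0h^\perp\Big]\\
&+\Big[\partial_z\big((I\Div f)\partial_za\big)-\partial_zu\cdot\nabla f-f\cdot\nabla\partial_za\Big].
\end{align*}
The first bracket is bounded by $C\eta Ze^{-\beta(S-s)}$ and the second by $CYe^{-\beta(S-s)}$. The maximum principle, applied to each component, gives
\begin{equation}\label{eq:Z}
Z\leq C\epsilon+CY+C\eta Z .
\end{equation}

For small $\eta$, \eqref{eq:Y} and \eqref{eq:Z} imply $Y+Z\leq C_0\epsilon$, with $C_0$ independent of $\delta_0$. If $C_0\delta_0<\delta_0^{1/2}$, it follows that $s_1=S$. This finishes the proof.\qed

\section{Construction of the initial datum and of an approximate solution} \label{sec:construction}

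We fix a base flow $V_*$, together with $x_*,\xi,\omega,\sigma,\varphi$ and $\delta_1$ as in Sect.~\ref{sec:instability}. We also fix a smooth $\chi:\T^2\to[0,1]$, not identically zero, whose support lies in $\{x\,|\,\|V_*(x,\cdot)-U_*\|_{C^1}<\delta_1/2\}$. In this section, $C$ denotes constants which depend only on these objects and on $f_0$.

Let $\delta>0$, and let $V\in\sD$ satisfy
\begin{equation}\label{eq:V}
\|V-V_*\|_{C^3}<\delta .
\end{equation}
We assume $\delta\leq\delta_2$. Here $\delta_2\leq1$ is so small that Lemma~\ref{lemma:growth} applies to $V(x,\cdot)+\theta\varphi\omega$ for all $x$ near $\supp\chi$ and all $|\theta|\leq\delta$. For such $x$ and $\theta$ we define the smooth function
$$
\gamma(x,\theta):=\gamma\big(\omega\cdot V(x,\cdot)+\theta\varphi\big).
$$

\subsection{The initial datum}

Fix an integer $n_0\geq10^4(1+\sigma^{-1})$.

\begin{defn}
A \emph{gauge} is an unbounded Lipschitz function $n:[0,\infty)\to[n_0,\infty)$ with $n(0)=n_0$ and $0\leq n'(\ell)\leq(1+\ell)^{-1}$.
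\end{defn}

The gauge will be chosen only in Sect.~\ref{sec:proofs}. All estimates below are therefore made uniformly over all gauges.

Given a gauge and a first frequency $\Lambda_1\in2\pi|\xi|\N$, we write $\ell_j:=\log\Lambda_j$ and $n_j:=n(\ell_j)$ for $j\geq1$. We let $\Lambda_{j+1}$ be the smallest element of $2\pi|\xi|\N$ with $\ell_{j+1}\geq\ell_j+(n_j\ell_j)^{-1/2}$. Note that $\Lambda_j\omega\in2\pi\Z^2$. We always assume $\Lambda_1\geq\Lambda_*$, where $\Lambda_*$ is large depending on $V$ and $\delta$. Since $n(\ell)\leq n_0+\log(1+\ell)$, we then have
\begin{equation}\label{eq:spacing}
(n_j\ell_j)^{-1/2}\leq\ell_{j+1}-\ell_j\leq2(n_j\ell_j)^{-1/2}.
\end{equation}

Let $\varrho_j$ be a standard non-negative mollifier on $\T^2$ at the scale $\Lambda_j^{-1/2}$, and let
$$
\Phi_j(\gamma):=\frac{\gamma^2}{4}\,n_j\log\frac{2\Lambda_j}{\gamma}.
$$
We define recursively
\begin{equation}\label{eq:seeds}
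\gamma_j(x):=\gamma\Big(x,\ \varrho_j*\sum_{i<j}\theta_i\,(x)\Big),\qquad\theta_j(x):=\delta\,\chi(x)\,e^{-\Phi_j(\gamma_j(x))}\cos(\Lambda_j\omega\cdot x).
\end{equation}
The initial datum is
\begin{equation}\label{eq:datum}
u_0(x,z):=V(x,z)+\varphi(z)\,\omega\sum_{j\geq1}\theta_j(x).
\end{equation}

We write $\lesssim$ for inequalities whose constants may depend, in addition, on $V$, on $\delta$ and on the number of derivatives. They never depend on $j$, $\Lambda_1$, the gauge, $\nu$ or $\mu$.

By Lemma~\ref{lemma:growth}~(a) we have $e^{-\Phi_j(\gamma_j)}\leq\Lambda_j^{-0.985\sigma n_j}$ if $\Lambda_*$ is large. Moreover $\sum_j\Lambda_j^{-2}\leq1$ and $0.005\,\sigma n_0\geq6$, so that
\begin{equation}\label{eq:tail}
\sum_{\Lambda_j\geq\Lambda}\Lambda_j^{4-0.985\sigma n_j}\leq\Lambda^{-0.98\,\sigma n(\log\Lambda)}\qquad\text{ for all }\Lambda\geq1 .
\end{equation}
By induction, all partial sums of the $\theta_j$ are bounded by $\delta$, and \eqref{eq:seeds} is well defined.

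The mollification gives $|\partial^\alpha\gamma_j|\lesssim\Lambda_j^{|\alpha|/2}$, and each derivative of $\Phi_j$ is $\lesssim\ell_j^2$. Hence, on $\supp\chi$,
\begin{equation}\label{eq:amplitude}
\big|\partial^\alpha\big(\chi e^{-\Phi_j(\gamma_j)}\big)\big|\lesssim\Lambda_j^{0.6|\alpha|}e^{-\Phi_j(\gamma_j)},\qquad\text{ and thus }\qquad\|\theta_j\|_{C^m}\lesssim\Lambda_j^{m-0.985\sigma n_j}.
\end{equation}
We increase $\Lambda_*$ so that $\sum_j\|\theta_j\|_{C^2}\leq\delta$. Since $\ov\varphi=0$ and the gauge is unbounded, we also conclude that for each fixed gauge
\begin{equation}\label{eq:close}
u_0\in\sD,\qquad\text{ and }\qquad u_0\to V\ \text{ in }\sD\ \text{ as }\Lambda_1\to\infty .
\end{equation}

\subsection{The approximate solution}

For a given viscosity we set
$$
L:=\log(1/\nu),\qquad S:=n(L)\,L .
$$

\begin{prop}\label{prop:approx}
There is $C_1\geq1$, depending only on the base flow, $\chi$ and $f_0$, with the following property. For every $\delta\leq\delta_2$, every $V$ as in \eqref{eq:V} and every integer $N\geq n_0$ there is $\nu_N>0$, independent of the gauge and of $\Lambda_1\geq\Lambda_*$, such that if
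$$
\nu\leq\min\{\nu_N,\Lambda_1^{-2}\},\qquad n(L)\leq N,\qquad\mu\in(0,1],
$$
then there is a smooth real field $a$, defined for $0\leq s\leq S$, with
\begin{enumerate}
\item $\|a(s)-V_*\|_{2,\nu}\leq C_1\delta$,
\item $\|\sN(a)(s)\|_\sharp\leq C_1\delta^2e^{-\beta(S-s)}$,
\item $\|u_0-a(0)\|_{1,\nu}\leq\delta^2e^{-\beta S}$,
\item $\|\nu\nabla a(s)\|_{L^2(\Omega)}\geq\delta/C_1$ for $S-1\leq s\leq S$.
\end{enumerate}
\end{prop}

\subsection{Proof of Prop.~\ref{prop:approx}}

From now on the constants in $\lesssim$ and $O(\cdot)$ may depend on $N$ as well, while the constants $C$ may not. We decrease $\nu_N$ finitely many times without further notice. Note that $n_0L\leq S\leq NL$. We set
$$
K:=\nu^{-0.7},\qquad K':=\nu^{-0.8},\qquad J:=\{j\,|\,K'<\Lambda_j\leq\nu^{-1.1}\},\qquad M:=\lceil20\sigma N\rceil+40 .
$$
Then $J$ has at most $\nu^{-1.1}$ elements, and
\begin{equation}\label{eq:M}
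\nu^{M/10-3}\leq\nu e^{-2\sigma S}.
\end{equation}
The frequencies up to $K'$ hardly evolve before the time $S$, and are treated by a Taylor expansion. Those in $J$ are treated by a WKB expansion. The remaining ones form the initial error.

\subsubsection{Step 1: the low frequencies}

For $R\in\{K,K'\}$, let $V_R:=V+\varphi\,\omega\sum_{\Lambda_j\leq R}\theta_j$. We denote the horizontal and vertical frequencies by $k\in2\pi\Z^2$ and $l\in\pi\Z$, and define
$$
[f]_{m,R}:=\sum_{k,l}(1+|k|+|l|)^2\,(1+|k|/R+|l|)^m\,|\widehat f(k,l)| .
$$
If $\Lambda_j\leq R$, then \eqref{eq:amplitude} gives
$$
[\theta_j\varphi\omega]_{m,R}\lesssim\sum_{p\leq m}R^{-p}\|\theta_j\|_{C^{p+4}}\lesssim\Lambda_j^{4-0.985\sigma n_j}.
$$
From \eqref{eq:tail} and $n(0.7L)\geq n(L)-1$ we infer
\begin{equation}\label{eq:VR}
[V_R]_{m,R}\lesssim1,\qquad[V_{K'}-V_K]_{m,K'}\lesssim e^{-0.68\sigma S}.
\end{equation}

The symbol of the bilinear operator $B$ is bounded by a constant times $\rho_1\rho_2$, where $\rho_i=1+|k_i|+|l_i|$ refers to the $i$-th argument. We have $(\rho_1+\rho_2)^2\rho_1\rho_2\leq2\rho_1^2\rho_2^2(\rho_1+\rho_2)$ and $\rho_i\leq R(1+|k_i|/R+|l_i|)$. Consequently
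\begin{equation}\label{eq:algebra}
[B(f,g)]_{m,R}\lesssim R\,[f]_{m+1,R}[g]_{m+1,R},\qquad[(\nu\Delta+\mu\partial_z^2-\sC)f]_{m,R}\lesssim R\,[f]_{m+2,R}.
\end{equation}

For a smooth field $f$, let $\sT f(s):=\sum_{p=0}^Ms^pb_p$, where $b_0=f$ and
$$
(p+1)b_{p+1}=\nu(\nu\Delta+\mu\partial_z^2-\sC)b_p-\nu\sum_{i=0}^pB(b_i,b_{p-i}).
$$
We set $b:=\sT V_K$ and $b':=\sT V_{K'}$. For $f=V_R$, induction using \eqref{eq:algebra} gives $[b_p]_{m,R}\lesssim(\nu R)^p$. Taking $R=K$, we find for $0\leq s\leq S$ and all $\alpha,l$ that
\begin{equation}\label{eq:b}
|\partial_x^\alpha\partial_z^lb|+|\partial_x^\alpha\partial_z^l\nabla b|\lesssim K^{|\alpha|},\qquad|\partial_x^\alpha\partial_z^l(b-V_K)|\lesssim\nu^{0.3}S\,K^{|\alpha|}.
\end{equation}

Now take $R=K'$. The polynomial $\sN(b')$ contains only powers $s^p$ with $p\geq M$, and their coefficients are $\lesssim(\nu K')^{p+1}$ in $[\,\cdot\,]_{0,K'}$. The same induction, applied to differences, gives $[b'-b]_{0,K'}\lesssim[V_{K'}-V_K]_{2M,K'}$. Since $\nu K'S\leq\nu^{1/10}$, we obtain with \eqref{eq:VR} that
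\begin{equation}\label{eq:bprime}
\|\sN(b')\|_\sharp\lesssim\nu^{M/10},\qquad\|b'-b\|_{C^2}\leq\delta e^{-0.6\sigma S},\qquad\|b'-V_*\|_{C^2}\leq C\delta .
\end{equation}

\subsubsection{Step 2: simultaneous growth}

For $x\in\supp\chi$ and $j\in J$ we set
$$
\gamma_\flat(x):=\gamma\big(\omega\cdot V_K(x,\cdot)\big),\qquad\kappa_j:=\nu\Lambda_j,\qquad E_j(s,x):=s(\kappa_j\gamma_\flat-\kappa_j^2)-\Phi_j(\gamma_\flat).
$$
The partial sums of the $\theta_i$ are uniformly Lipschitz. Together with \eqref{eq:tail}, this gives $|\gamma_j-\gamma_\flat|\lesssim\Lambda_j^{-1/2}+K^{-1}\lesssim\nu^{0.4}$, and therefore
\begin{equation}\label{eq:match}
|\Phi_j(\gamma_j)-\Phi_j(\gamma_\flat)|\leq1 .
\end{equation}
So $\delta\chi e^{E_j}$ is the expected amplitude of the $j$-th wave. The next lemma is the reason for our choice of $\Phi_j$ and $\Lambda_j$.

\begin{lemma}\label{lemma:exponents}
Let $x\in\supp\chi$.
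\begin{enumerate}
\item For $0\leq s\leq S$ we have $\sum_{j\in J}(1+\kappa_j)^2e^{E_j(s,x)}\leq Ce^{-0.7\sigma(S-s)}$.
\item There is $j\in J$ such that $\kappa_j\geq C^{-1}$ and $E_j(s,x)\geq-C$ for $S-1\leq s\leq S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $n=n(L)$ and $r_j:=\log(2\kappa_j/\gamma_\flat)=\ell_j-L+\log(2/\gamma_\flat)$. Then $|r_j|\leq0.21L$, and completing the square gives
\begin{equation}\label{eq:square}
E_j(S,x)=\frac{\gamma_\flat^2}{4}\Big[-S(e^{r_j}-1)^2+(n-n_j)L-n_jr_j\Big].
\end{equation}
By the definition of a gauge, $|n-n_j|\leq|\ell_j-L|/(0.8L)\leq\frac14$. Hence
$$
|(n-n_j)L-n_jr_j|\leq(n+2)|r_j|+C .
$$
Also, by \eqref{eq:spacing},
\begin{equation}\label{eq:gaps}
\tfrac12S^{-1/2}\leq\ell_{j+1}-\ell_j\leq3S^{-1/2}\qquad\text{ for }j\in J .
\end{equation}

Suppose that $|r_j|\leq1$. Then $r_j^2/3\leq(e^{r_j}-1)^2\leq3r_j^2$. If $L\geq2N$, we also have
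$$
(n+2)|r_j|\leq\frac{Sr_j^2}{6}+\frac{3(n+2)^2}{2S}\leq\frac{Sr_j^2}{6}+1 .
$$
It follows that
\begin{equation}\label{eq:gaussian}
-C(1+Sr_j^2)\leq E_j(S,x)\leq C-C^{-1}Sr_j^2\qquad\text{ if }|r_j|\leq1 .
\end{equation}
As $\Lambda_1\leq\nu^{-1/2}$, \eqref{eq:spacing} and \eqref{eq:gaps} provide $j\in J$ with $|r_j|\leq3S^{-1/2}$. For this index $\kappa_j$ is comparable to $1$ and $|\partial_sE_j|\leq C$. This proves (b).

By \eqref{eq:gaps} and \eqref{eq:gaussian}, the indices with $|r_j|\leq1$ contribute at most $C$ to the sum in (a) at $s=S$. If $|r_j|\geq1$, then $(e^{r_j}-1)^2\geq0.39$ and $(n+2)|r_j|\leq0.22S$, so that $E_j(S,x)\leq-0.1\sigma S$. Moreover,
$$
\sum_{j\in J}(1+\kappa_j)^2\leq\nu^{-2}\leq e^{0.001\sigma S}.
$$
This proves (a) for $s=S$. It also holds for $s=0$, because $\Phi_j(\gamma_\flat)\geq0.78\sigma S$ for $j\in J$. Each $E_j$ is affine in $s$, so H\"older's inequality gives (a) for all $s\in[0,S]$.
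\end{proof}

\subsubsection{Step 3: the growing waves}

Let
$$
\sL v:=\partial_sv+\nu B(b,v)+\nu B(v,b)+\nu\sC v-\nu^2\Delta v-\nu\mu\,\partial_z^2v
$$
be the linearization of $\sN$ at $b$. Fix $j\in J$, and abbreviate $\Lambda=\Lambda_j$, $\kappa=\kappa_j\leq\nu^{-0.1}$ and $A(x):=A_{V_K(x,\cdot)}(\omega)$. A direct computation gives
$$
e^{-\ii\Lambda\omega\cdot x}\,\sL\big(e^{\ii\Lambda\omega\cdot x}g\big)=\big(\partial_s+\kappa^2+\ii\kappa A(x)\big)g+\sR g,
$$
where
\begin{align*}
\sR g:={}&\ii\kappa\,A_{(b-V_K)(s,x,\cdot)}(\omega)\,g+\nu\Big[b\cdot\nabla g+g\cdot\nabla b-(I\Div b)\partial_zg-(I\Div g)\partial_zb+\sC g\Big]\\
&-2\ii\kappa\nu\,\omega\cdot\nabla g-\nu^2\Delta g-\nu\mu\,\partial_z^2g+2\ii\nu\big[q(\Lambda\omega+D)-q(\Lambda\omega)\big]\,\ov{b\otimes g}.
\end{align*}
Only the last term is non-local in $x$. Let $\sR_M$ be obtained from $\sR$ by replacing $q(\Lambda\omega+D)$ with its Taylor polynomial of degree $M$ at $\Lambda\omega$. By homogeneity, $|\partial^\alpha q(\Lambda\omega)|\lesssim\Lambda^{1-|\alpha|}$. The Taylor remainder at $\Lambda\omega+k$ is $\lesssim\Lambda^{-M}|k|^{M+1}$ for all $k$. Indeed, for $|k|\leq\Lambda/2$ this is Taylor's theorem, and for $|k|\geq\Lambda/2$ each term obeys the bound separately. Summing the Fourier series, we get
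\begin{equation}\label{eq:remainder}
\|(\sR-\sR_M)g\|_\sharp\lesssim\nu\Lambda^{-M}\|\ov{b\otimes g}\|_{C^{M+3}(\T^2)}.
\end{equation}

We write $g\in\sO(\rho)$ if $g$ is smooth, vanishes for $x\notin\supp\chi$, and satisfies
$$
|\partial_x^\alpha\partial_z^lg(s,x,z)|\lesssim\rho\,K^{|\alpha|}e^{E_j(s,x)}\qquad\text{ for all }\alpha,l\text{ and }0\leq s\leq S .
$$
The operator $\sR_M$ is a differential operator in $x$. We have $\nu K=\nu^{0.3}$, $\kappa\leq\nu^{-0.1}$ and $K\leq\Lambda$. With \eqref{eq:b}, inspection of each term shows that
\begin{equation}\label{eq:gain}
\sR_M:\ \sO(\rho)\to\sO(\nu^{0.2}S\rho).
\end{equation}

Next, consider the propagator $P(s,x):=\exp\big(-s(\kappa^2+\ii\kappa A(x))\big)$. We claim that for $x\in\supp\chi$ and $0\leq s\leq S$,
\begin{equation}\label{eq:P}
\|\partial_x^\alpha P(s,x)\|_{C^l\to C^l}\lesssim K^{|\alpha|}e^{s(\kappa\gamma_\flat(x)-\kappa^2)}.
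\end{equation}
For $\alpha=0$ this is Lemma~\ref{lemma:growth}~(b). For $\alpha\neq0$, Duhamel's formula expresses $\partial_x^\alpha P$ as a sum of $p$-fold time integrals. Each contains $p+1$ propagators whose times add up to $s$, and $p$ factors $\kappa\,\partial^{\alpha_i}A$ with $\alpha_i\neq0$ and $\sum_i\alpha_i=\alpha$. By \eqref{eq:b} at $s=0$ we have $\|\partial^{\alpha_i}A\|_{C^l\to C^l}\lesssim K^{|\alpha_i|-1}$. Since $\kappa S\leq K$, \eqref{eq:P} follows.

Now define
$$
g^j_0(s):=\delta\chi e^{-\Phi_j(\gamma_j)}P(s)(\varphi\omega),\qquad g^j_{p+1}(s):=-\int_0^sP(s-s')\,\sR_Mg^j_p(s')\dd s',\qquad g^j:=\sum_{p=0}^Mg^j_p .
$$
We have $\Lambda^{0.6}\leq K$. So \eqref{eq:amplitude}, \eqref{eq:match} and \eqref{eq:P} give $g^j_0\in\sO(1)$. By \eqref{eq:gain}, \eqref{eq:P} and $\nu^{0.2}S^2\leq\nu^{0.1}$, it follows that
\begin{equation}\label{eq:gp}
g^j_p\in\sO(\nu^{p/10})\qquad\text{ for }0\leq p\leq M .
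\end{equation}
For the leading term we also need a bound whose constant does not depend on $V$ or $N$. Since $\|V_K(x,\cdot)\|_{C^3}\leq C$, Lemma~\ref{lemma:growth}~(b) and \eqref{eq:match} yield
\begin{equation}\label{eq:g0}
\|g^j_0(s,x,\cdot)\|_{C^2}\leq C\delta e^{E_j(s,x)}.
\end{equation}

By construction,
$$
\big(\partial_s+\kappa^2+\ii\kappa A+\sR\big)g^j=\sR_Mg^j_M+(\sR-\sR_M)g^j .
$$
We have $e^{E_j}\leq C$ by Lemma~\ref{lemma:exponents}, and $K/\Lambda\leq\nu^{0.1}$. Hence \eqref{eq:remainder} and \eqref{eq:gp} bound the right-hand side by $O(\nu^{M/10-1.1})$ in $\|\cdot\|_\sharp$. We set
$$
v:=\Re\sum_{j\in J}e^{\ii\Lambda_j\omega\cdot x}g^j .
$$
Then $v(0)=\varphi\,\omega\sum_{j\in J}\theta_j$. Summing over $j$ and using \eqref{eq:M}, we obtain
\begin{equation}\label{eq:Lv}
\|\sL v\|_\sharp\lesssim\nu e^{-2\sigma S}.
\end{equation}
A derivative $\nu\partial_{x_i}$ which falls on $g^j$ gains the factor $\nu K=\nu^{0.3}$. Therefore \eqref{eq:gp}, \eqref{eq:g0} and Lemma~\ref{lemma:exponents}~(a) give
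\begin{equation}\label{eq:v}
\|v(s)\|_{2,\nu}\leq\big(C\delta+O(\nu^{0.1})\big)\sup_{x\in\supp\chi}\sum_{j\in J}(1+\kappa_j)^2e^{E_j(s,x)}\leq C\delta e^{-0.7\sigma(S-s)}.
\end{equation}

\subsubsection{Step 4: conclusion}

Let $a:=b'+v$. Item (a) of Prop.~\ref{prop:approx} follows from \eqref{eq:bprime} and \eqref{eq:v}. Next,
$$
\sN(a)=\sN(b')+\sL v+\nu B(b'-b,v)+\nu B(v,b'-b)+\nu B(v,v).
$$
By \eqref{eq:M}, \eqref{eq:bprime} and \eqref{eq:Lv}, the first two terms are at most $\delta^2e^{-2\sigma S}$ in $\|\cdot\|_\sharp$. By \eqref{eq:bilinear}, \eqref{eq:bprime} and \eqref{eq:v}, the others are at most $C\delta^2e^{-1.3\sigma(S-s)}$. This proves (b).

We have $u_0-a(0)=\varphi\,\omega\sum_{\Lambda_j>\nu^{-1.1}}\theta_j$. By \eqref{eq:tail} and \eqref{eq:amplitude}, its $C^1$ norm is $\lesssim e^{-1.078\sigma S}$. As $\beta=1.05\sigma$, this proves (c).

It remains to show (d). By \eqref{eq:bprime}, \eqref{eq:gp} and Lemma~\ref{lemma:exponents}~(a),
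$$
\nu\,\omega\cdot\nabla a=\Re\sum_{j\in J}\ii\kappa_je^{\ii\Lambda_j\omega\cdot x}g^j_0+O(\nu^{0.1})\qquad\text{ in }L^\infty .
$$
We square and integrate. By \eqref{eq:gaps}, all non-zero frequencies $\Lambda_i\pm\Lambda_j$ have modulus at least $K'/(2\sqrt S)$. After one integration by parts, the oscillating terms therefore add up to
$$
\lesssim\frac{K\sqrt S}{K'}\int_{\supp\chi}\Big(\sum_{j\in J}\kappa_je^{E_j}\Big)^2\dd x\lesssim\nu^{0.1}\sqrt S .
$$
Hence
$$
\|\nu\nabla a(s)\|_{L^2}^2\geq\frac12\int_{\T^2}\sum_{j\in J}\kappa_j^2\,\|g^j_0(s,x,\cdot)\|_{L^2(0,1)}^2\dd x-O(\nu^{0.1}\sqrt S).
$$
Let $S-1\leq s\leq S$ and $x\in\supp\chi$, and take $j$ from Lemma~\ref{lemma:exponents}~(b). Then $\kappa_js$ is large. So Lemma~\ref{lemma:growth}~(c) and \eqref{eq:match} give
$$
\kappa_j\|g^j_0(s,x,\cdot)\|_{L^2(0,1)}\geq C^{-1}\delta\chi(x).
$$
This proves (d), and with it Prop.~\ref{prop:approx}.\qed

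\section{Proof of Thms.~\ref{thm:dense} and \ref{thm:generic} and of Cor.~\ref{cor:selection}} \label{sec:proofs}

\begin{proof}[Proof of Thm.~\ref{thm:dense}]
Let $V_*$ be a base flow. With the constants of Props.~\ref{prop:stability} and \ref{prop:approx}, we fix $\delta\leq\delta_2$ such that
$$
C_1\delta\leq\delta_0\qquad\text{ and }\qquad2C_0C_1\delta^2\leq\frac{\delta}{2C_1},
$$
and we set $\sE_*:=\delta^2/(4C_1^2)$. Let $V\in\sD$ satisfy \eqref{eq:V}. Note that $\delta$ and $\sE_*$ do not depend on $V$.

We may assume that the thresholds $\nu_N$ of Prop.~\ref{prop:approx} decrease to zero. Since they do not depend on the gauge, we can now choose a gauge which grows so slowly that
$$
n(\ell)\leq N\qquad\text{ for all }\ell\leq\log(1/\nu_{N+1})\text{ and all }N\geq n_0 .
$$
For any $\Lambda_1\geq\Lambda_*$, let $u_0$ be given by \eqref{eq:datum}. Every sufficiently small $\nu$ lies in some interval $[\nu_{N+1},\nu_N]$ and satisfies $\nu\leq\min\{\nu_0,\Lambda_1^{-2}\}$. Then $n(L)\leq N$, so Prop.~\ref{prop:approx} applies.

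Let $u$ be the solution of $\sN(u)=0$ with datum $u_0$. Prop.~\ref{prop:stability} with $\epsilon=C_1\delta^2$ yields
\begin{equation}\label{eq:final}
\|u(s)-a(s)\|_{1,\nu}\leq C_0C_1\delta^2\qquad\text{ for }0\leq s\leq S .
\end{equation}
Together with Prop.~\ref{prop:approx}~(d), this gives $\|\nu\nabla u(s)\|_{L^2}\geq\delta/(2C_1)$ for $S-1\leq s\leq S$. In the original time,
\begin{equation}\label{eq:dissipated}
\nu\int_0^{\nu S}\|\nabla u^{\nu,\mu}(t)\|_{L^2}^2\dd t=\int_0^S\|\nu\nabla u(s)\|_{L^2}^2\dd s\geq\sE_* .
\end{equation}
Since $S\leq L^2$ for small $\nu$, we obtain \eqref{eq:anomaly}.

By \eqref{eq:close}, such data $u_0$ come arbitrarily close to $V$ in $\sD$. Taking $V=V_*$ and using Prop.~\ref{prop:base} finishes the proof.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:generic}]
Let $V_*$, $\delta$ and $\sE_*$ be as in the previous proof. The set
$$
\sU(V_*):=\{V\in\sX\,|\,\|V-V_*\|_{C^3}<\delta\}
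$$
is open in $\sX$, because $H^5$ embeds into $C^3$. We have just seen that the data \eqref{eq:datum} which satisfy \eqref{eq:final} and \eqref{eq:dissipated} for all small $\nu$, with one and the same $\sE_*$, are dense in $\sU(V_*)$.

Let $u_0$ be such a datum and fix a small $\nu$. By \eqref{eq:final} and Prop.~\ref{prop:approx}~(a), we have $\nu|\nabla u^{\nu,\mu}|+|\partial_zu^{\nu,\mu}|\leq C$ for $t\leq\nu S$, uniformly in $\mu$. Let $g$ be the difference between $u^{\nu,\mu}$ and the solution with another datum in $\sX$. The energy estimate for $g$ reads
$$
\frac12\frac{\rm d}{{\rm d}t}\|g\|_{L^2}^2+\nu\|\nabla g\|_{L^2}^2\leq\frac C\nu\|g\|_{L^2}^2+C\|\nabla g\|_{L^2}\|g\|_{L^2}.
$$
It implies $\nu\int_0^{\nu S}\|\nabla g\|_{L^2}^2\dd t\leq Ce^{CS}\|g(0)\|_{L^2}^2$. So for this $\nu$, inequality \eqref{eq:anomaly} holds with the constant $\sE_*/2$ for all data in a neighbourhood of $u_0$.

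Let $G_k$ be the interior of the set of data in $\sU(V_*)$ for which \eqref{eq:anomaly} holds with the constant $\sE_*/2$ for some $\nu<1/k$. We have shown that $G_k$ is dense in $\sU(V_*)$. All data in $\bigcap_kG_k$ have the property stated in the theorem. Hence the exceptional data form a meagre subset of $\sU(V_*)$.

Finally, $\sX$ is separable, so by Prop.~\ref{prop:base} it contains a countable dense set of base flows. The union of the corresponding sets $\sU(V_*)$ is open and dense. Thus the exceptional data are meagre in $\sX$.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:selection}]
Let $t_0>0$. By \eqref{eq:energy} and \eqref{eq:anomaly}, for large $k$ we have $\frac12\|u^{\nu_k,\mu_k}(t)\|_{L^2}^2\leq\frac12\|u_0\|_{L^2}^2-\sE_*$ for all $t\geq t_0$. Weak-$\ast$ lower semicontinuity gives \eqref{eq:drop}.

Suppose that $(u,w,p)$ is a weak solution with datum $u_0$. We test with $\phi=\psi(t)u_0$, which is allowed by approximation since $u_0\in C^1$. The pressure term vanishes because $\Div\ov{u_0}=0$, and the remaining flux terms are integrable in time. Hence $t\mapsto\int_\Omega u(t)\cdot u_0$ agrees almost everywhere with a continuous function whose value at $t=0$ is $\|u_0\|_{L^2}^2$. By \eqref{eq:drop}, however, this function is at most $\|u_0\|_{L^2}(\|u_0\|_{L^2}^2-2\sE_*)^{1/2}$. This is a contradiction.
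\end{proof}

\appendix

\section{Two facts on Fourier multipliers} \label{app}

\begin{lemma}\label{lemma:app}
\begin{enumerate}
\item Let $\vartheta>0$, and let $P$ be a $C^4$ function on $\R^2\setminus\{0\}$ with values in a Banach space. Suppose that $\|\partial^\alpha P(k)\|\leq|k|^{1-|\alpha|}e^{-\vartheta|k|^2}$ for $|\alpha|\leq4$. Then the inverse Fourier transform of $P$ is bounded by $C(\vartheta)(1+|X|)^{-3}$.
\item For smooth periodic matrix fields $G$ on $\R^2$ we have $\|QG\|_{L^\infty}\leq C(\|G\|_{L^\infty}+\|\nabla^2G\|_{L^\infty})$, where $C$ does not depend on the period.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a smooth partition of unity adapted to the annuli $|k|\sim2^j$, $j\in\Z$.

(a) After up to four integrations by parts, the $j$-th piece has an inverse Fourier transform bounded by $C2^{3j}e^{-\vartheta4^j/8}(1+2^j|X|)^{-4}$. Summing over $j$ gives the claim.

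(b) The $j$-th pieces of $q(k)$ and of $|k|^{-2}q(k)$ have kernels whose $L^1(\R^2)$ norms are $C2^j$ and $C2^{-j}$, respectively. We apply the former to $G$ for $j\leq0$ and the latter to $\Delta G$ for $j>0$, and sum.
\end{proof}

\end{document}
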